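\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\bP{{\mathbf P}}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Sonin space and the Montgomery--Odlyzko law]{Sonin space, Euler products and the Montgomery--Odlyzko law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The prolate operator on Sonin's space accounts for the density of the zeros of zeta, but not for their oscillations or their random matrix statistics. We show that both appear when the Euler factors are placed in the inner product. For almost every twist of the Euler product by a character of $\Q_+^*$, the generator of scaling on the resulting space has selfadjoint extensions whose spectrum obeys three laws at once: the Riemann--von Mangoldt formula, the explicit formula in the ultraviolet limit, and the GUE law for correlations of every order, with no restriction on Fourier support. No random matrix enters the definition of the operator. Without twist, we obtain the GUE law for the semilocal Sonin spaces in an iterated limit.
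\end{abstract}

\maketitle

\section{Introduction}

An operator whose spectrum is to resemble the zeros of the Riemann zeta function has three tests to pass \cite{BK}. Its eigenvalues must have the right density. They must oscillate around this density as the primes dictate through the explicit formula. At the scale of the mean spacing they must follow the GUE law conjectured by Montgomery \cite{Mo} and observed by Odlyzko.

Sonin's space consists of the even functions in $L^2(\R)$ which vanish on $[-\lambda,\lambda]$ together with their Fourier transform. Connes and Moscovici \cite{CM} found that a square root of the prolate operator on this space passes the first test; see \cite{RRT,TWW} for the subsequent analysis of its spectrum. The operators which Burnol \cite{B1,B2} attached to Sonin's space through the theory of de Branges pass it as well. These constructions involve the archimedean place only. To bring in the primes, Connes, Consani and Moscovici \cite{CCM} studied the semilocal Sonin spaces. They showed that the underlying vector space does not depend on the finite set of places, while the inner product acquires the Euler factors as a weight. We prove here that this change of inner product produces the two missing laws.

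Let $\chi$ be a character of the discrete group $\Q_+^*$, that is, a choice of a number $\chi(p)$ of modulus one for each prime. ``Almost every'' refers to Haar measure. Put $L_X(s,\chi)=\prod_{p\le X}(1-\chi(p)p^{-s})^{-1}$ and, for $X\ge16$,
\begin{equation}\label{mu}
\mu_{X,\chi}(dt)=\frac{\sqrt{\log\log X}}{\log X}\,\big|L_X(\tfrac12-it,\chi)\big|^{-2}dt .
\end{equation}
After Mellin transform, the semilocal inner product for the places $\infty$ and $p\le X$ is, up to a constant, that of $L^2(\mu_{X,1})$ \cite[\S4]{CCM}. As $X\to\infty$, the products $L_X(s,\chi)$ converge for almost every $\chi$ to a function $L(s,\chi)$ on $\Re s>\frac12$, and the measures \eqref{mu} converge in probability to a measure $\mu_\chi$ \cite{SW,GW}. Let $\cH_\chi$ be Sonin's space for $\lambda=1$, formed with the measure $\mu_\chi$ (see Section \ref{sectop}). The generator of scaling is a symmetric operator in $\cH_\chi$ with deficiency indices $(1,1)$.

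\begin{thm}\label{main}
For almost every $\chi$, every selfadjoint extension of the generator of scaling in $\cH_\chi$ has a simple discrete spectrum $\{\gamma\}$ with the following properties.\newline
$(i)$~The number of eigenvalues in $[0,T]$ is
$$N(T)=\frac T{2\pi}\Big(\log\frac T{2\pi}-1\Big)+O(\log^2T).$$
$(ii)$~For every $y>0$ one has
$$\sum_\gamma\frac y{(\gamma-t)^2+y^2}=\frac12\log\frac t{2\pi}+\Re\frac{L'}L\big(\tfrac12+y-it,\chi\big)+r_y(t),$$
where $\frac1T\int_T^{2T}|r_y(t)|\,dt\to0$ as $T\to\infty$.\newline
$(iii)$~For $t$ uniform in $[T,2T]$, the points $\tilde\gamma=(\gamma-t)\frac{\log T}{2\pi}$ converge in law to the sine process. For all $n\ge1$ and $f\in C_c(\R^n)$,
\begin{equation}\label{gue}
\frac1T\int_T^{2T}\!\!\sum_{\substack{\gamma_1,\dots,\gamma_n\\ \rm distinct}}\!\!f(\tilde\gamma_1,\dots,\tilde\gamma_n)\,dt\longrightarrow\int_{\R^n}f(x)\det\Big(\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big)dx .
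\end{equation}
\end{thm}

Statement $(ii)$ is the explicit formula for the Poisson kernel. It implies Landau's formula, so that every prime power is visible in the spectrum with its exact coefficient (Corollary \ref{landau}). In $(iii)$ the operator is fixed and the average is over the energy alone, as in Montgomery's conjecture. The theorem does not cover $\chi=1$ and makes no assertion about the zeros of $\zeta$. For $\chi=1$ we prove the GUE law for the semilocal spaces in an iterated limit (Theorem \ref{thmtriv}).

Two earlier results are essential. Saksman and Webb \cite{SW} showed that random Euler products give rise to critical Gaussian multiplicative chaos. Chhaibi and Najnudel \cite{CN} showed that the Verblunsky coefficients of critical chaos on the circle are those which Killip and Nenciu \cite{KN} found for random unitary matrices. In the hybrid model of zeta \cite{GHK} the primes and the random matrix are separate inputs, and the operator of Valk\'o and Vir\'ag \cite{VV}, whose spectrum is the sine process, contains no primes. Here the Euler product is the only input besides Sonin's space.

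Section \ref{sectop} constructs the operators and proves $(i)$. Section \ref{sectchaos} describes $\mu_\chi$ at small scales. In Section \ref{sectlocal} we show that the reproducing kernel is asymptotically a local function of the measure, the same for Sonin's space as for polynomials on the circle. This step follows the localization method for Christoffel functions of \cite{MNT,Lu}. An ergodic argument then identifies the boundary condition and gives $(iii)$ in Section \ref{sectsine}. Section \ref{sectexplicit} proves $(ii)$, Section \ref{secttriv} treats $\chi=1$, and Section \ref{sectrems} collects some remarks.

\section{The scaling operator on weighted Sonin spaces}\label{sectop}

We write $z=x+iy$, $s=\frac12-iz$, $\br z=(1+|z|^2)^{1/2}$, $F^*(z)=\overline{F(\bar z)}$ and
$$G_\lambda(z)=\lambda^{iz}\pi^{-s/2}\Gamma(s/2).$$
Let $\cB_\lambda$ be the space of entire functions $F$ such that $F/G_\lambda$ and $F^*/G_\lambda$ are polynomially bounded on $y\ge0$. For a measure $\mu$ on $\R$ put
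$$\cH_\lambda(\mu)=\Big\{F\in\cB_\lambda\ \Big|\ \|F\|^2:=\int|F/G_\lambda|^2d\mu<\infty\Big\}.$$
The map $f\mapsto\pi^{-s/2}\Gamma(s/2)\int_0^\infty f(u)u^{-s}du$ identifies Sonin's space with $\cH_\lambda(dt)$ \cite{dB,B1}. It turns the generator $i(u\partial_u+\frac12)$ of scaling into multiplication by $z$. The semilocal spaces are the $\cH_\lambda(\mu_{X,1})$, and by definition $\cH_\chi=\cH_1(\mu_\chi)$.

Our measures may be singular, and we control them as follows. For an integer $R\ge1$ let $\rho_R(\nu)=\nu([-R,R])/\min\nu(I)$, where $I$ runs over the intervals $[\frac kR,\frac{k+1}R]\subset[-R,R]$, $k\in\Z$. Put
$$C(\nu)=\sup_RR^{-Q}\rho_R(\nu)\ge1,$$
where $Q$ is a large integer fixed in Section \ref{sectchaos}. If $\nu([-1,1])=1$ then
\begin{equation}\label{poly}
\nu([-R,R])\le C(\nu)R^Q,\qquad\nu(I)\ge C(\nu)^{-1}R^{-Q}.
\end{equation}

\begin{lem}\label{apriori}
Let $g$ be holomorphic and without zeros on $y\ge0$, with $|g'/g|\le c\br z$ for $0\le y\le1$. Let $f$ be entire, with $f/g$ and $f^*/g$ polynomially bounded on $y\ge0$. Assume that $\nu([-1,1])=1$ and that $\int_I|f/g|^2d\nu\le1$ for all intervals $I$ of length one. Then
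$$|f(z)|+|f^*(z)|\ll_cC(\nu)^{1/2}\br z^Q|g(z)|,\qquad y\ge0.$$
\end{lem}

\begin{proof}
Let $m_N=\sup_\R|f/g|\br x^{-N}$, which is finite for some integer $N\ge Q$. By Phragm\'en--Lindel\"of, $|f|,|f^*|\le m_N|z+i|^N|g|$ on $y\ge0$. Hence $|f|\ll m_N\br x^N|g(x)|$ on the disc of radius $1/\br x$ about a real point $x$, and Cauchy's estimate gives $|(f/g)'(x)|\ll m_N\br x^{N+1}$.

Take $A\ge1$, $R=\lceil A\br x^2\rceil$, and an interval $I\ni x$ as in \eqref{poly}. At some point of $I$ one has $|f/g|\le\nu(I)^{-1/2}$. Therefore
$$|f/g|(x)\le c_NA^{-1}m_N\br x^{N-1}+(2A)^{Q/2}C(\nu)^{1/2}\br x^Q,$$
where $c_N\ge1$ depends only on $c$ and $N$. Descending induction shows that $m_Q<\infty$. The choice $N=Q$, $A=2c_Q$ then gives $m_Q\ll C(\nu)^{1/2}$.
\end{proof}

We obtain elements of $\cB_\lambda$ from P\'olya's function $\Pi(z)=K_{iz/2}(a)$, $a=2\pi\lambda^2$, which is real and even. With $\alpha=-iz/2$, Basset's integral and one integration by parts give
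$$\frac{\Pi(z)}{G_\lambda(z)}=\pi^{-1/4}\,\frac{\Gamma(\alpha+\frac12)}{\Gamma(\alpha+\frac14)}\,\frac{2\alpha+1}a\int_0^\infty\frac{u\sin(au)\,du}{(1+u^2)^{\alpha+3/2}} .$$
Thus $\Pi\in\cB_\lambda$ and, uniformly for $\lambda\ge1$,
\begin{equation}\label{basset}
|\Pi/G_\lambda|\ll\br z^{5/4},\qquad y\ge0 .
\end{equation}
As $r\to\infty$, uniformly for $a\le r/2$, one also has \cite{Du}
\begin{equation}\label{debye}
K_{ir}(a)=\frac{\sqrt{2\pi}\,e^{-\pi r/2}}{(r^2-a^2)^{1/4}}\Big(\sin\big(r\operatorname{arcosh}\tfrac ra-\sqrt{r^2-a^2}+\tfrac\pi4\big)+o(1)\Big).
\end{equation}

Assume that $C(\mu)<\infty$. By Lemma \ref{apriori} with $g=G_\lambda$, the space $\cH_\lambda(\mu)$ is complete and point evaluations are continuous. It contains $\Pi/P$ for every polynomial $P$ of large degree dividing $\Pi$. It is stable under $F\mapsto F^*$, and under $F\mapsto F/(z-w)$ when $F(w)=0$. It is therefore a de Branges space without common zeros \cite[Theorem 23]{dB}. Its reproducing kernel has the form
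\begin{equation}\label{kernel}
k(z,w)=\frac{E(z)\overline{E(w)}-E^*(z)\overline{E^*(w)}}{2\pi i(\bar w-z)},
\end{equation}
where $E$ is entire with no zeros on $y\ge0$, and $\Theta=E^*/E$ has modulus $<1$ on $y>0$.

Multiplication by $z$, on its maximal domain, is symmetric with deficiency indices $(1,1)$. Any selfadjoint extension $D$ has simple spectrum, equal to a level set $\{\Theta=\eta\}$ with $|\eta|=1$ (see \cite[\S6]{KW}). Changing $E$ by a phase we take $\eta=1$. The spectrum is then the set of zeros of the real entire function $\Delta=(E-E^*)/2i$, which we call the spectral determinant. The eigenfunctions are the $\Delta(z)/(z-\gamma)$, so $\Delta\in\cB_\lambda$. By \eqref{kernel},
\begin{equation}\label{diag}
\pi y\,k(z,z)=v(z)|\Delta(z)|^2,\qquad v=\Re\frac{1+\Theta}{1-\Theta},
\end{equation}
and $v$ is a positive harmonic function on $y>0$.

\begin{prop}\label{count}
Let $\lambda=1$, $C(\mu)<\infty$ and $h=\log|\Delta/G_1|$. Then $h(z)=O(\log2\br z)$ for $y\ge1$. The operator $D$ has $O(\log2\br t)$ eigenvalues in $[t,t+1]$, and it satisfies Theorem \ref{main}\,$(i)$.
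\end{prop}

\begin{proof}
Riemann's function $\Xi=\frac12s(s-1)\zeta(s)G_1$, divided by a suitable polynomial, belongs to $\cH_1(\mu)$, and $|\zeta(s)|\gg1$ for $y\ge1$. Together with Lemma \ref{apriori}, this shows that $\log(k(z,z)/|G_1(z)|^2)=O(\log2\br z)$ for $y\ge1$. Harnack's inequality gives the same bound for $\log v$, and \eqref{diag} gives it for $h$.

It follows that $|\Delta|\le(2\br t)^{O(1)}|\Delta(t+2i)|$ on the disc of radius $5$ about $t+2i$. Jensen's formula now bounds the number of eigenvalues in $[t,t+1]$. By Backlund's argument it also bounds the variation of $\arg\Delta$ on $[t,t+2i]$ by $O(\log2\br t)$. For $y\ge2$ one has $\nabla h=O(y^{-1}\log2\br z)$. Integrating along the path $2i,\ iT,\ T+iT,\ T+2i$, we see that $\arg(\Delta/G_1)$ changes by $O(\log^2T)$ between $2i$ and $T+2i$. The argument principle and Stirling's formula give the result.
\end{proof}

\section{Euler products and critical chaos}\label{sectchaos}

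We first recall the reference model. Let $\omega\ge0$ be smooth, even, positive definite and supported in $[-1,1]$, with $\omega(0)=1$. Let $U_b$, $b\ge1$, be the centered stationary Gaussian processes on $\R$, with independent increments in $b$, of covariance $2\int_1^b\omega(ut)\,du/u$. The measures $M^{(b)}=\sqrt{\log b}\;b^{-1}e^{U_b}dt$ converge in probability to a measure $M$ without atoms. The moments of order $\pm\frac12$ of $M^{(b)}([0,1])$ are bounded for $b\ge e$. For these facts see \cite{DRSV1,DRSV2,Po}. By construction
\begin{equation}\label{star}
M=b^{-1}e^{U_b}M_b,
\end{equation}
where $M_b$ is independent of $U_b$ and has the law of $I\mapsto b^{-1}M(bI)$. The restrictions of $M_b$ to sets at distance $\ge1/b$ are independent. Moreover $\E\,U_b(t)^2=2\log b$ and $\E\,U_b'(t)^2\ll b^2$. So the oscillation of $U_b$ on an interval of length $\epsilon/b$, $\epsilon\le2$, has $L^m$ norms $O_m(\epsilon)$ and bounded exponential moments.

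We use three further results.
\begin{itemize}
\item[(a)] \cite[Theorem 1.1]{JS}. Take two sequences of smooth centered Gaussian processes $V_j$ on $[0,1]$. Assume that the difference of their covariances is uniformly bounded and tends to zero uniformly away from the diagonal. If, for some constants $a_j$, the measures $a_je^{V_j-\E V_j^2/2}dt$ converge in law to a measure without atoms for one sequence, then they converge to the same law for the other.
\item[(b)] \cite[Theorem 1.7]{SW}. On an extension of the probability space one has $-2\log|L_X(\frac12-it,\chi)|=V_X(t)+e_X(t)$ on $[0,1]$. Here $V_X$ is centered Gaussian with covariance $2\sum_{p\le X}\cos(t\log p)/p$, the $e_X$ converge uniformly almost surely, and $\sup_{X,t}|e_X(t)|$ has all exponential moments.
\item[(c)] \cite[Theorem 1.1]{GW}. The measures \eqref{mu} converge in probability. This is stated there for the exponent $+2$. One passes to $-2$ by changing each $\chi(p)$ to $-\chi(p)$, since $\prod(1-\chi(p)^2p^{-1+2it})$ converges locally uniformly almost surely.
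\end{itemize}
We define $\mu_\chi$ as the limit along a fixed sequence of $X$ for which the convergence is almost sure. Translation of $\mu_\chi$ by $t$ then corresponds to the ergodic flow $\chi_t(p)=\chi(p)p^{it}$.

Let $\mu^\circ$ be the critical chaos on $\R/2\pi\Z$, viewed as a periodic measure. It is obtained like $M$ from the Gaussian Fourier sums of covariance $2\sum_{k\le b}\cos(kt)/k$. Up to a constant it is the measure considered in \cite{CN}; see \cite[\S1.3]{CN} and \cite{JS}.

\begin{lem}\label{coupling}
$(i)$~Each of $\mu_\chi$, $\mu^\circ$ can be coupled with $M$ so as to equal $e^\psi M$ on $[0,1]$, where $\psi$ is continuous and $\sup|\psi|$ has all exponential moments.\newline
$(ii)$~There is $c$ such that $\E\,\mu(I)^{1/4}\ll1$ and $\E\,\mu(I)^{-1/4}\ll|I|^{-c}$ for all intervals with $|I|\le1$ and all $\mu\in\{M,\mu^\circ,\mu_\chi,\mu_{X,\chi}\}$, uniformly in $X$.
\end{lem}

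\begin{proof}
$(i)$~Put $b=\log X$. By the prime number theorem, the covariances of $V_X$ and $U_b$ are both $2\log\min(1/|t|,b)+O(1)$ on $[-1,1]$, and they converge uniformly away from $0$. The difference of the limits is smooth, because the first one is $2\log|\zeta(1+it)|$ plus a smooth function. Extend this difference to an even element of $C_c^\infty(\R)$ and split its Fourier transform into positive and negative parts. This gives independent smooth stationary Gaussian processes $h_1,h_2$ such that (a) applies to $V_X+h_1$ and $U_b+h_2$. Hence $e^{h_1-e_\infty}\mu_\chi$ has the law of a constant multiple of $e^{h_2}M$, which gives the coupling. The same argument applies to $\mu^\circ$.

$(ii)$~Use the analogue of \eqref{star} for $M^{(b)}$, splitting at the scale $1/|I|$ if $b|I|\ge e$, and use the density of $M^{(b)}$ directly otherwise. This gives $\E\,M^{(b)}(I)^{-1/2}\ll|I|^{-c}$. Kahane's convexity inequality transfers the bounds of order $\pm\frac12$ to the other Gaussian processes, whose covariances differ by $O(1)$. One concludes by (b), the Cauchy--Schwarz inequality, Fatou's lemma and stationarity.
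\end{proof}

The magnification of a measure $\mu$ at the point $t$ and the scale $\ell$ is
$$\mu_{t,\ell}(I)=\mu(t+\ell I)/\mu([t-\ell,t+\ell]).$$
For the measures of Lemma \ref{coupling}\,$(ii)$ and $\ell\le1$, the Cauchy--Schwarz inequality gives, with a new $c$,
\begin{equation}\label{crude}
\E\,\rho_R(\mu_{t,\ell})^{1/8}\ll(R/\ell)^c .
\end{equation}
For $\mu=M$ the right side can be replaced by $R^{2c}$. This is clear if $R\ell\ge1$, and otherwise \eqref{star} with $b=1/(R\ell)$ reduces it to the case $\ell=1/R$. We now fix $Q\ge8(5c+2)$. Then for $u\ge1$,
\begin{equation}\label{tail}
{\rm Prob}\big(\rho_R(\mu_{t,\ell})>uR^Q\big)\ll u^{-1/8}R^{-2}\quad\text{if $\mu=M$ or $R\ge\ell^{-1/4}$.}
\end{equation}
In particular $C(\mu_\chi)<\infty$ almost surely, and Proposition \ref{count} proves Theorem \ref{main}\,$(i)$.

\begin{lem}\label{zoom}
There is a law $\bP$ on measures without atoms, invariant and ergodic under the flow $\nu\mapsto\nu_{x,1}$, with the following property. For $\mu\in\{M,\mu^\circ,\mu_\chi\}$ and $\ell\to0$, the law of $\mu_{0,\ell}$ tends to $\bP$ for the vague topology, and every moment of $\log C(\mu_{0,\ell})$ stays bounded.
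\end{lem}

\begin{proof}
Let $\ell<\epsilon\le1/R$ and apply \eqref{star} with $b=\epsilon/\ell$. On $[-R,R]$ the measure $M_{0,\ell}$ is a copy of $M_{0,\epsilon}$ times a density whose logarithm has supremum $O(\epsilon R)$ in mean square. The laws of the $M_{0,\ell}$ are tight by \eqref{tail}, so they form a Cauchy family, and the limit has no atoms. Invariance comes from the stationarity of $M$.

Next take $|x|\ge4R$ and $b=2/(\ell|x|)$. The normalized restrictions of $M_{0,\ell}$ to $[-R,R]$ and $x+[-R,R]$ are then independent up to densities whose logarithms are $O(R/|x|)$. Thus $\bP$ is mixing. The moment bounds for $M$ follow from \eqref{tail}. For the other two measures apply Lemma \ref{coupling}\,$(i)$ at $t=\frac12$, and use \eqref{tail} for $R\ge\ell^{-1/4}$.
\end{proof}

We call a sequence of random measures $\nu_j$ \emph{good} if it tends to $\bP$ in law and every moment of $\log C(\nu_j)$ stays bounded. By Skorokhod's theorem, after passing to a subsequence we may then assume that almost surely $\nu_j\to\nu$ and $C(\nu_j)$ is bounded. Two good sequences can be realized with the same limit $\nu$.

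We need the analogue of Lemma \ref{zoom} for a fixed $\chi$. Let $\ell_j=e^{-\sqrt j}$, so that $\ell_{j+1}/\ell_j\to1$ and $\sum\ell_j^\epsilon<\infty$ for all $\epsilon>0$. Denote by $\cP$ the Poisson integral of the upper half-plane, and put
$$Y_\ell(x)=\log\mu_\chi([x-\ell,x+\ell])-\E\log\mu_\chi([-\ell,\ell]),\qquad H(z)=\log|L(s,\chi)|.$$
Part $(ii)$ below recovers the field from its chaos, an idea found in \cite{BSS}.

\begin{prop}\label{quenched}
For almost every $\chi$ the following holds whenever $T\to\infty$ and $\ell\to0$ through the values $\ell_j$, with $t$ uniform in $[T,2T]$.\newline
$(i)$~The measures $(\mu_\chi)_{t,\ell}$ are good.\newline
$(ii)$~For $K$ compact in $y>0$, the mean of $\sup_{z\in K}|(\cP Y_\ell+2H)(t+z)|$ tends to $0$.
\end{prop}

\begin{proof}
We first let $t$ vary in $J=[\frac14,\frac34]$, and use Lemma \ref{coupling}\,$(i)$ and \eqref{star} with $b=\ell^{-1/2}$. On the window $|\tau-t|\le\ell^{3/4}$ the oscillation of $\psi$ tends to zero uniformly and is at most $2\sup|\psi|$. That of $U_b$ has $L^m$ norms $O_m(\ell^{1/4})$. The $R>\ell^{-1/4}$ contribute to $\log C$ a term whose moments are $O(\ell^{1/4})$, by \eqref{tail}. These bounds are summable over $j$.

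If $Z_t$ is a translation covariant function of the restriction of $M_b$ to the window, then by independence
$${\rm Var}\int_J\phi(t)Z_t\,dt\ll\ell^{1/2}\,\|\phi\|_\infty^2\,{\rm Var}\,Z_0 .$$
With $\nu=(M_b)_{t,\ell}$, we apply this to
$$\Phi(\nu),\qquad\Big(\log\max_{R\le\ell^{-1/4}}R^{-Q}\rho_R(\nu)\Big)^m,\qquad\log M_b([t-\ell,t+\ell]).$$
Here $\Phi$ runs through a countable convergence determining family of compactly supported Lipschitz functions of finitely many integrals $\nu(f)$, $0\le f\in C_c(\R)$. The variances of these three variables are $O(\log^2\ell)$, and $\nu$ has the law of $M_{0,\sqrt\ell}$. We obtain three facts.
\begin{enumerate}
\item The average of $\Phi((\mu_\chi)_{t,\ell_j})$ over $J$ tends almost surely to $\int\Phi\,d\bP$.
\item The supremum over large $j$ of $\int_J\log^mC((\mu_\chi)_{t,\ell_j})\,dt$ is integrable.
\item For bounded $\phi$, the integrals $\int_J\phi\,Y_{\ell_j}$ converge almost surely, and the supremum of their moduli has mean $O(\|\phi\|_\infty)$.
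\end{enumerate}
For (3) one also uses that $\int_J\phi\,U_b$ is a martingale in $b$, bounded in $L^2$.

Sum (3) over translates of $J$. The harmonic functions $\cP Y_{\ell_j}$ converge locally uniformly, almost surely and with an integrable majorant, to a centered limit $Y$. A change of finitely many $\chi(p)$ multiplies $\mu_\chi$ by the corresponding ratio of Euler factors, and so leaves $Y+2H$ unchanged. By Kolmogorov's zero-one law $Y(z)+2H(z)$ is constant. Its mean is zero, so it vanishes.

Finally suppose that $f_j(\chi)\to0$ almost surely, with $\sup|f_j|$ integrable. Birkhoff's theorem applied to each $\sup_{j\ge j_0}|f_j|$ shows that $\frac1T\int_T^{2T}|f_j(\chi_t)|dt\to0$ almost surely as $j,T\to\infty$. This gives $(ii)$ and, by (1), the convergence in $(i)$. The moment bounds follow from (2) and Birkhoff's theorem.
\end{proof}

\section{Local limits of reproducing kernels}\label{sectlocal}

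For $\sigma>0$ let $\cH^\sigma(\nu)$ be the space of entire functions in $L^2(\nu)$ which are $O(\br z^Ne^{\pi\sigma|y|})$ for some $N$. Put
$$q_\sigma(z)=\sup\big\{|f(z)|^2\ \big|\ f\in\cH^\sigma(\nu),\ \|f\|\le1\big\}.$$
We compare two families of spaces with $\cH^\sigma(\nu)$. In both, $k^\flat$ denotes the reproducing kernel.

\emph{Sonin spaces.} Let $t\to\infty$, $B=\log(t/2\pi\lambda^2)\to\infty$ and $\ell B\to2\pi\sigma$. Put $g(z)=G_\lambda(t+\ell z)/|G_\lambda(t)|$. The space consists of the functions $f(z)=F(t+\ell z)$, $F\in\cH_\lambda(\mu)$, with $\|f\|^2=\int|f/g|^2d\mu_{t,\ell}$. Thus
\begin{equation}\label{flat}
k^\flat(z,w)=\mu([t-\ell,t+\ell])\,|G_\lambda(t)|^{-2}\,k(t+\ell z,t+\ell w).
\end{equation}
By Stirling's formula, $|g(z)|\to e^{\pi\sigma y}$ locally uniformly. For all $t\ge1$ and $\ell\le1$ one also has $|g'/g|\ll\ell(|B|+\log2\br z)$ on $0\le y\le1$.

\emph{Polynomials.} Let $\mu$ be $2\pi$-periodic, $\ell=2\pi/n$ with $n\to\infty$, and $m/n\to\sigma$. Put $g(z)=e^{-i\pi(m-1)z/n}$. The space consists of the functions $f(z)=g(z)P(e^{i\ell z})$, $\deg P<m$. Here $\|f\|^2$ is the integral of $|f|^2d\mu_{0,\ell}$ over one period.

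In both cases Lemma \ref{apriori} applies with a uniform constant. In the lower bounds and convergence statements which follow, it is understood for Sonin spaces that $\lambda\ge1$ and $\sigma=1$.

\begin{lem}\label{local}
Consider a sequence of spaces of either kind. Assume that their magnified measures $\nu_j$ tend to a measure $\nu$ without atoms, and that $C(\nu_j)$ is bounded.\newline
$(i)$~One has $\limsup k_j^\flat(z,z)\le q_\sigma(z)$.\newline
$(ii)$~For $\sigma'<\sigma$ one has $\liminf k_j^\flat(z,z)\ge q_{\sigma'}(z)>0$.\newline
$(iii)$~If $q_{\sigma'}(x)\to q_\sigma(x)$ as $\sigma'\uparrow\sigma$ for all rational $x$, then $k_j^\flat$ converges locally uniformly to a kernel which depends only on $\nu$ and $\sigma$.
\end{lem}

\begin{proof}
$(i)$~By Lemma \ref{apriori}, a sequence with $\|f_j\|\le1$ has a locally uniformly convergent subsequence. Its limit lies in $\cH^\sigma(\nu)$ and has norm $\le1$.

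$(ii)$~Let $f\in\cH^{\sigma'}(\nu)$. Multiply it by $\phi(\epsilon z)$, where $\phi$ is a Schwartz function of exponential type with $|\phi|\le1=\phi(0)$ on $\R$. We may thus assume that $f$ decreases rapidly on $\R$ and has type $<\pi\sigma$. It suffices to approximate $f$ locally uniformly with convergence of the norms. For polynomials take $\sum_{r\in\Z}(-1)^{(m-1)r}f(z+rn)$, which belongs to the space by Poisson summation. The norms converge by \eqref{poly}.

For Sonin spaces, \eqref{debye} gives constants $c_j\asymp t^{-1/4}|G_\lambda(t)|$ and phases $\vartheta_j$ such that
$$S_j(x):=\Pi(t+\ell x)/c_j=\sin(\pi x+\vartheta_j)+o(1)$$
on compact subsets of $\R$. It also gives $|S_j/g|\ll1$ for $|\ell x|\le t/2$. For the other $x$, \eqref{basset} gives $|S_j/g|\ll\br x^2$. By Phragm\'en--Lindel\"of, $|S_j/g|\ll\br z^2$ on $y\ge0$. Along a subsequence, $S_j$ therefore tends to $S(z)=\sin(\pi z+\vartheta)$ locally uniformly in $\C$.

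Let $P$ be a polynomial of degree $Q+2$ dividing $S$. The cardinal series of $Pf$ at the zeros of $S$ converges uniformly on horizontal strips, and the zeros of $P$ contribute no terms to it. Hence $f$ is a limit, locally uniformly and in $L^2(\nu)$, of linear combinations of functions $S/P_1$, where $P_1$ has degree $Q+3$ and divides $S$. Move the zeros of $P_1$ to the nearby zeros of $S_j$. The resulting quotients $S_j/P_{1,j}$ belong to our spaces and tend to $S/P_1$. They are $O(\br x^{-Q-1}|g|)$ on $\R$, so their norms converge by \eqref{poly}.

$(iii)$~For rational $x$, any limit point $f$ of $k_j^\flat(\cdot,x)$ lies in $\cH^\sigma(\nu)$ and satisfies $f(x)=q_\sigma(x)\ge\|f\|^2$. By the parallelogram law there is only one such function. The kernels are locally bounded, so Vitali's theorem concludes.
\end{proof}

The functions $S_j/P_{1,j}$ have squared norm $O(C(\mu_{t,\ell}))$, whatever the measure. Together with Lemma \ref{apriori}, this shows that for Sonin spaces, for fixed $z$ with $y>0$ and for $B$ large,
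\begin{equation}\label{twosided}
C(\mu_{t,\ell})^{-1}\ll_zk^\flat(z,z)\ll_zC(\mu_{t,\ell}).
\end{equation}

We now turn to the circle; see \cite{Si} for the standard identities. Let $\varphi_m$ be the orthonormal polynomials of $\mu^\circ$ and $\varphi_m^\#$ the reversed polynomials. The Christoffel--Darboux formula reads
\begin{equation}\label{cd}
\kappa_m(u):=\sum_{j<m}|\varphi_j(u)|^2=|\varphi_{m-1}^\#(u)|^2\,\frac{1-|b_m(u)|^2}{1-|u|^2},\qquad b_m=\frac{u\,\varphi_{m-1}}{\varphi_{m-1}^\#}.
\end{equation}
By \cite[Theorem 2.1]{CN}, the Verblunsky coefficients $\alpha_j$ of $\mu^\circ$ are independent and rotation invariant, and $|\alpha_j|^2$ has the law ${\rm Beta}(1,j+1)$. Let $\eta$ be an independent uniform phase. The Schur parameters of $\eta b_m/u$ are $(-\eta\bar\alpha_{m-2},\dots,-\eta\bar\alpha_0,\eta)$. Geronimus' theorem and \cite{KN} then give
\begin{equation}\label{cue}
\frac{1+\eta b_m(u)}{1-\eta b_m(u)}=\sum_{i=1}^mw_i\,\frac{u_i+u}{u_i-u}.
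\end{equation}
Here the $u_i$ are the eigenvalues of a Haar distributed matrix in $U(m)$, and $(w_i)$ is an independent uniform point of the simplex.

The sums $\sum w_iu_i^{-r}$, $r\ge1$, are orthogonal by rotation invariance. Their mean squares are $(m+\min(r,m))/(m(m+1))\le2/m$. Subtracting $1$ from \eqref{cue} and taking the mean square of both sides, we get
\begin{equation}\label{schur}
\E\,\frac{|b_m(u)|^2}{1-|b_m(u)|^2}\le\frac{2|u|^2}{m(1-|u|^2)}.
\end{equation}

\begin{lem}\label{cont}
Let $\nu$ have the law $\bP$. For $y\ge0$ and $\sigma'<\sigma$,
$$0\le\E\log\frac{q_\sigma(z)}{q_{\sigma'}(z)}\le2\pi(\sigma-\sigma')y+4\log\frac\sigma{\sigma'}.$$
In particular the hypothesis of Lemma \ref{local}\,$(iii)$ holds almost surely for $\sigma=1$.
\end{lem}

\begin{proof}
By the Szeg\H o recursion, the mean of $|\varphi_m|^2$ over $\alpha_{m-1}$ is equal to $|\varphi_{m-1}^\#|^2(m|b_m|^2+1)/(m-1)$. From \eqref{cd} and \eqref{schur} we deduce, for $m\ge2$,
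$$\E\log\frac{\kappa_{m+1}(u)}{\kappa_m(u)}\le\E\,\frac{|\varphi_m(u)|^2}{\kappa_m(u)}\le\frac4{m-1}.$$
Fatou's lemma extends this to $|u|=1$. For polynomials one has
$$k^\flat(z,z)=\mu^\circ([-\ell,\ell])\,e^{2\pi(m-1)y/n}\kappa_m(e^{i\ell z}),$$
and the sequence $\mu^\circ_{0,\ell}$ is good. Apply Lemma \ref{local}\,$(i)$ with $m/n\to\sigma'$, and Lemma \ref{local}\,$(ii)$ with $m/n\to\sigma_1>\sigma$. Fatou's lemma gives the bound with $\sigma_1$ in place of $\sigma$ on the right. Let $\sigma_1\downarrow\sigma$.
\end{proof}

We write $k_\nu$ for the limit kernel when $\sigma=1$. For each $z$ with $y\ge0$ one has $k_\nu(z,z)=q_1(z)$ almost surely.

\section{The sine process}\label{sectsine}

The kernel $k_\nu$ determines a circle of possible spectra. It remains to see that a given extension $D$ selects a uniformly distributed point of this circle.

\begin{prop}\label{sine}
Let $D_j$ be a selfadjoint extension of multiplication by $z$ in $\cH_{\lambda_j}(\mu_j)$, where $\lambda_j\ge1$ and $C(\mu_j)<\infty$. Assume that $B_j=\log(T_j/2\pi\lambda_j^2)\to\infty$, let $\ell\sim2\pi/B_j$, and let $t$ be uniform in $[T_j,2T_j]$. If the sequence $(\mu_j)_{t,\ell}$ is good, then $\Sigma_j=({\rm Spec}\,D_j-t)/\ell$ converges to the sine process, in law and in the sense of all correlation functions.
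\end{prop}

\begin{proof}
It suffices to argue along subsequences.

\emph{Step 1: the possible spectra.} Formula \eqref{kernel} holds for $k^\flat$ in the Sonin case. For polynomials with $m=n$ it holds with $\Theta(z)=b_n(e^{2\pi iz/n})$, provided $\bar w-z$ is replaced by $d(\bar w-z)$, where $d(z)=\frac n\pi\sin\frac{\pi z}n$. In the Sonin case put $d(z)=z$.

For $\Im w>0$ the function $E_w(z)=d(z-\bar w)k^\flat(z,w)$ is proportional to $E-\overline{\Theta(w)}E^*$. So \eqref{kernel} holds with $E_w$ in place of $E$, up to a positive factor determined by $k^\flat(w,w)$. Also $\Theta_w=E_w^*/E_w$ is the composite of $\Theta$ with an automorphism of the disc, and $\Theta_w(w)=0$.

These identities pass to the limit kernel $k_\nu$. The limit $E_w$ has no zeros on $y>0$ by Hurwitz's theorem. It has none on $\R$ because $k_\nu(x,x)>0$. Thus the $\Theta_w$ converge near every point of the closed half-plane to nonconstant inner functions, which differ from one another by automorphisms of the disc.

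Call a function \emph{adapted} to $k_\nu$ if it is the composite of these limits with an automorphism. Call it \emph{centered} if it tends to $0$ along the sequence $2^ri$. If one adapted function is centered, the centered ones are exactly its multiples by phases. Both notions are covariant under real translations, the second by the Schwarz--Pick lemma.

\emph{Step 2: the circle.} Let $\Theta_n^\circ(z)=\eta b_n(e^{2\pi iz/n})$. By \eqref{schur}, the mean of $|\Theta_n^\circ|^2/(1-|\Theta_n^\circ|^2)$ at $iy$ is at most $1/(2\pi y)$. So the automorphisms of Step 1 are tight, and along a subsequence $\Theta^\circ_n$ converges, jointly with the measures, to a centered function $\Theta^\circ$ adapted to $k_\nu$. Given $\nu$, its phase is uniform. Its law is invariant under translations, by \eqref{cue}.

Again by \eqref{cue}, the boundary measure of $\Re\frac{1+\Theta^\circ}{1-\Theta^\circ}$ is the sine process with independent exponential weights. In particular $\{\Theta^\circ=1\}$ is the sine process. This weighted process is mixing, since the sine process is \cite{So}. By the Herglotz representation, a centered function is determined by this boundary measure. Hence the law of $\Theta^\circ$ is ergodic under translations.

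\emph{Step 3: the boundary condition.} The set $\Sigma_j$ is a level set of the function $\Theta_i$ of Step 1. Along a subsequence, $(k_j^\flat,\Sigma_j)$ therefore converges in law to $(k_\nu,\Sigma)$, where $\Sigma$ is a level set of an adapted function. By Step 2 there is a unique centered adapted function $\Theta$ with $\Sigma=\{\Theta=1\}$.

Replacing $t$ by $t+\ell x$ changes its law by $o(1)$ in total variation. It translates $\Sigma_j$ and, up to a positive factor, $k_j^\flat$. So the law of $\Theta$ is translation invariant, and so is the law of $\eta\Theta$ for each fixed phase $\eta$. The average of these laws over $\eta$ is the law of $\Theta^\circ$. As that law is ergodic, $\eta\Theta$ has the law of $\Theta^\circ$ for almost every $\eta$. The latter is invariant under phases, so $\Theta$ itself has this law, and $\Sigma$ is the sine process.

\emph{Step 4: correlations.} The set $\Sigma_j$ consists of the zeros of $\eta_jE_i-E_i^*$ for some phase $\eta_j$. Put $C=C((\mu_j)_{t,\ell})$. This function is $O(C)$ on each fixed disc, by Lemma \ref{apriori}. Its modulus at $i$ is $2k^\flat_j(i,i)\gg1/C$, by \eqref{twosided}. By Jensen's formula $\Sigma_j$ has $O(\log2C)$ points in each fixed interval. All moments of this number are bounded, so the correlation functions converge.
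\end{proof}

Take $\lambda=1$ and $\mu=\mu_\chi$, and let $\ell$ be the $\ell_j$ closest to $2\pi/\log T$. Propositions \ref{quenched} and \ref{sine} then prove Theorem \ref{main}\,$(iii)$. The proof also gives the analogue for $\Delta$ of the conjecture made for $\zeta$ in \cite{CNN}.

\begin{cor}
In Theorem \ref{main}\,$(iii)$, the entire function $\Delta(t+2\pi z/\log T)/\Delta(t)$ converges in law to $\lim_{R\to\infty}\prod_{x\in\Sigma,\,|x|<R}(1-z/x)$, where $\Sigma$ is the sine process.
\end{cor}

\begin{proof}
The function $\Delta(t+\ell z)$ is proportional to $\eta_jE_i-E_i^*$, so the ratio converges along the subsequences of Step 3. The limit is real, of exponential type and polynomially bounded on $\R$, and its zero set is $\Sigma$. Cartwright's factorization theorem identifies it.
\end{proof}

\section{The explicit formula}\label{sectexplicit}

Fix $\chi$ in the set of full measure found above, and take $\lambda=1$ and $\ell$ as at the end of Section \ref{sectsine}. Constants may depend on $\chi$ and $D$. We study the function
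\begin{equation}\label{w}
W(z)=\log\frac{4\pi y\,k(z,z)}{|G_1(z)|^2}=2h(z)+\log4v(z).
\end{equation}
Let $0<\delta<1$ and $R\ge1$, and put $a=R\ell$ and $\epsilon=e^{-2\pi\delta R}$. Define $W^\delta$ like $W$, with the same measure but with $\lambda'=e^{-\pi\delta/\ell}$ in place of $1$. This corresponds to $\sigma=1+\delta$ in Section \ref{sectlocal}. Multiplication by $\lambda'^{\,iz}$ embeds $\cH_1(\mu_\chi)$ isometrically in $\cH_{\lambda'}(\mu_\chi)$, so $W\le W^\delta$. We write $W_a(x)=W(x+ia)$, and likewise $W_a^\delta$.

\begin{lem}\label{sandwich}
For $y>0$,
$$\cP W_a(z)\le W(z+ia)\le\cP W_a^\delta(z)+\log(1+a/y)-2\log(1-\epsilon).$$
\end{lem}

\begin{proof}
The function $h$ is harmonic on $y\ge a$, is bounded above by $O(\log2\br z)$, and satisfies $h(iy)=O(\log y)$ at infinity. So it is the Poisson integral of its values on the line $y=a$. By Jensen's inequality, $\log v$ is at least the Poisson integral of its values there. This proves the lower bound.

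For the upper bound we use the entire function
$$\phi(z)=\frac{1-e^{2\pi i\delta(z+ia)/\ell}}{z+ia}.$$
It satisfies $|\phi(ia)|=(1-\epsilon^2)/2a$, and $|\phi(x)|\le(1+\epsilon)/|x+ia|$ on $\R$. Let $F\in\cH_\chi$ have norm one. For real $x$, the function $F(z)\phi(z-x)\lambda'^{\,iz}$ belongs to $\cH_{\lambda'}(\mu_\chi)$. Estimating its value at $x+ia$ by the reproducing kernel gives
$$|F/G_1|^2(x+ia)\le\frac{e^{W_a^\delta(x)}\,p(x)}{(1-\epsilon)^2},\qquad p(x)=\frac a\pi\int\frac{|F/G_1|^2(\tau)\,\mu_\chi(d\tau)}{(\tau-x)^2+a^2}.$$
Note that $\int p=1$. If $P_z$ is the Poisson kernel, Jensen's inequality gives
$$\int P_z\log p\le\int P_z\log P_z=-\log4\pi y.$$
Now $\log|F/G_1|^2(z+ia)$ is at most the Poisson integral of its values on the line $y=a$. Take the supremum over $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,$(ii)$]
Means are taken over $t\in[T,2T]$, and $z$ stays in a compact subset of $y>0$. At first $R$ and $\delta$ are fixed. We estimate the Poisson integrals of Lemma \ref{sandwich} at $t+z$.

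\emph{Distant points.} Both $C((\mu_\chi)_{1,\ell})$ and $1/\mu_\chi([1-\ell,1+\ell])$ are at most $\ell^{-O(1)}$. Lemma \ref{apriori}, applied at the point $1$ and the scale $\ell$, therefore gives $W_a\le W_a^\delta\le O(\log T\br x)$. In the other direction, $\log v(x+ia)=O(\log T\br x)$ by Harnack's inequality. The integral of $|h(\cdot+ia)|$ over $[x,x+1]$ is $O(\log2\br x)$, by the Poisson formula at $x+2i$, Proposition \ref{count} and the upper bound for $h$. Also $Y_\ell(x)=O(\log T\br x)$. So the points outside $J_T=[T/2,4T]$ contribute $O(T^{-1}\log T)$ to the Poisson integrals of $W_a$, $W_a^\delta$ and $Y_\ell$.

\emph{Nearby points.} Proposition \ref{quenched} applies to each of the three dyadic pieces of $J_T$. We use Lemma \ref{local}\,$(i)$ for $\lambda'$, Lemma \ref{local}\,$(iii)$ for $\lambda=1$, and the uniform integrability given by \eqref{twosided}. With Lemma \ref{cont} this yields
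$$\limsup\frac1{|J_T|}\int_{J_T}(W_a^\delta-W_a)\le\E\log\frac{q_{1+\delta}(iR)}{q_1(iR)}-2\pi\delta R\le4\delta .$$

Next let $\Psi(x)=\log(k^\flat(iR,iR)/|g(iR)|^2)$, formed at the point $x$. By \eqref{flat}, $W_a-\Psi+Y_\ell$ is a constant of size $O(\log T)$. For $\tau$ uniform in a dyadic piece of $J_T$, the process $x\mapsto\Psi(\tau+\ell x)$ is uniformly integrable. It converges in law, locally uniformly, to
$$x\mapsto\log k_{\nu_{x,1}}(iR,iR)-2\pi R.$$
This process is stationary and ergodic by Lemma \ref{zoom}. So the averages of $\Psi$ over $[\tau,\tau+N\ell]$ tend in mean to a constant, the same for the three pieces, when $T\to\infty$ and then $N\to\infty$. On such intervals the Poisson kernel varies by a factor $1+O(N\ell)$. Hence the Poisson integral of $\Psi$ over $J_T$ tends in mean to that constant.

\emph{Conclusion.} Combine these estimates with Lemma \ref{sandwich} and Proposition \ref{quenched}\,$(ii)$. There are constants $c_T$ such that the mean of
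\begin{equation}\label{szego}
|W(t+z+ia)-2H(t+z)-c_T|
\end{equation}
is $O(\delta+|\log(1-\epsilon)|)+o(1)$, locally uniformly in $z$. Take $\delta=R^{-1/2}$ and let $R\to\infty$ slowly with $T$, so that $a\to0$. Then the mean of \eqref{szego} tends to zero.

Put $v_t(z)=v(t+z+ia)/v(t+i+ia)$. By \eqref{w}, the expression inside \eqref{szego} is $f_t+\log v_t$, where $f_t$ is harmonic and differs by a constant from $2h(t+z+ia)-2H(t+z)$. The $v_t$ lie in the compact set of positive harmonic functions equal to $1$ at $i$. The Laplacian of $\log v_t$ is $-|\nabla v_t|^2/v_t^2$, and it tends to zero in mean as a distribution. Hence $v_t\to1$ in probability, and by Harnack's inequality $\log v_t\to0$ in mean, locally uniformly.

It follows that $f_t\to0$ in mean in $L^1_{\rm loc}$. Since $f_t$ is harmonic, its gradient tends to zero in mean, locally uniformly. The local suprema of the second derivatives of $H(t+\cdot)$ have bounded mean for almost every $\chi$, by Birkhoff's theorem, so the shift by $ia$ can be dropped. Thus $(\partial_yh-\partial_yH)(t+iy)\to0$ in mean. This is the assertion, because Hadamard's factorization and Stirling's formula give
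$$\partial_yh(t+iy)=\sum_\gamma\frac y{(\gamma-t)^2+y^2}-\frac12\log\frac t{2\pi}+O(1/t).\qedhere$$
\end{proof}

\begin{cor}\label{landau}
In Theorem \ref{main}, put $\rho=\frac12-i\gamma$. For every $x>1$,
$$\sum_{T<\gamma\le2T}x^\rho=-\frac T{2\pi}\Lambda(x)\chi(x)+o(T),$$
where the main term is zero unless $x$ is a prime power.
\end{cor}

\begin{proof}
Take $y=1$ in $(ii)$, multiply by $x^{-it}$ and integrate over $[T,2T]$. By Proposition \ref{count} the left side gives $\pi x^{-1}\sum x^{-i\gamma}+O(\log^2T)$. The Dirichlet series of $L'/L$ converges absolutely on this line, so the right side gives $-\frac T2\Lambda(x)\chi(x)x^{-3/2}+o(T)$.
\end{proof}

\section{Semilocal Sonin spaces, case $\chi=1$}\label{secttriv}

In this section the operators involve no random choice. For each $X$ and $\lambda$, fix a selfadjoint extension of the generator of scaling in the semilocal Sonin space $\cH_\lambda(\mu_{X,1})$. Given $B$ and $f\in C_c(\R^n)$, put $T=2\pi\lambda^2e^B$ and $\tilde\gamma=(\gamma-t)B/2\pi$. Let $\mathcal E_f(B,X,\lambda)$ be the difference of the two sides of \eqref{gue}.

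\begin{thm}\label{thmtriv}
For all $n$ and $f$, and for every choice of the extensions,
$$\lim_{B\to\infty}\ \limsup_{X\to\infty}\ \limsup_{\lambda\to\infty}\ |\mathcal E_f(B,X,\lambda)|=0 .$$
\end{thm}

\begin{proof}
Let $\ell=2\pi/B$. The measure $(\mu_{X,1})_{t,\ell}$ equals $(\mu_{X,\chi})_{0,\ell}$ for $\chi(p)=p^{it}$. This measure and $\log C$ of it are continuous functions on the finite dimensional torus of the $\chi(p)$, $p\le X$. As $\lambda\to\infty$, the Kronecker--Weyl theorem replaces the average over $t$ by the Haar average.

As $X\to\infty$, the measure $(\mu_{X,\chi})_{0,\ell}$ tends to $(\mu_\chi)_{0,\ell}$ in probability, and each $\rho_R$ converges. The bounds \eqref{crude} and \eqref{tail} are uniform in $X$, so the moments of $\log C$ converge too. As $B\to\infty$, Lemma \ref{zoom} applies.

If the theorem failed, a diagonal choice of $(B_j,X_j,\lambda_j)$ would therefore give a good sequence along which $\mathcal E_f$ stays away from zero. This contradicts Proposition \ref{sine}.
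\end{proof}

\section{Final remarks}\label{sectrems}

\subsection{The origin of the unitary class}
Without primes the measure $\nu$ is a multiple of Lebesgue measure. Lemma \ref{local} then gives the Paley--Wiener kernel, and the spectrum is locally an arithmetic progression. With all the primes, the logarithm of the weight has covariance $2\log(1/|t|)+O(1)$. The coefficient $2$ comes from the simple pole of $\zeta$ at $s=1$, and it is the value which corresponds in \cite{CN} to the unitary group. For these operators, GUE statistics are thus traced to the prime number theorem and to the exponent $-2$ in the semilocal inner product.

\subsection{The zeros of zeta}
For $\chi=1$ and $\lambda=1$, the hypothesis of Proposition \ref{sine} would concern the phases $p^{it}$, $t\in[T,2T]$, for primes as large as arbitrary powers of $T$. In that range the phases cannot be treated as independent, since their sums are governed by the zeros of $\zeta$. This is why Theorem \ref{main} needs a generic twist and Theorem \ref{thmtriv} needs $\lambda\to\infty$. Montgomery's conjecture for $\zeta$ itself remains open.

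\end{document}
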